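# The viscosity method without the logarithmic entropy condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** The compactness theorems of the viscosity method for minimal surfaces assume that the penalization is $o(1/\log\sigma^{-1})$. We show that $o(1)$ suffices and that this is optimal. No penalization is needed at all for Palais–Smale sequences of the area in the intrinsic Lipschitz norm. In both cases a subsequence converges, with multiplicity one and no loss of area, to branched free boundary minimal surfaces of controlled topology. The domain may be non-orientable. For domains of higher dimension the limit is an integral varifold.

## 1. Introduction

Let $M\subset\mathbb R^Q$ be an isometrically embedded closed Riemannian manifold. Let $N\subset M$ be a closed embedded submanifold with $1\le\dim N<\dim M$. Let $\Sigma$ be a compact $d$-manifold, $d\ge2$, possibly with boundary and possibly non-orientable. All maps $\Phi:\Sigma\to M$ send $\partial\Sigma$ into $N$.

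We write $V(\Phi,U)$ for the varifold induced by $\Phi|_U$, and $V(\Phi)=V(\Phi,\Sigma)$. A varifold is *free boundary (f.b.) stationary* if its first variation vanishes on all vector fields on $M$ tangent to $N$. A *f.b. minimal surface* is a nonconstant smooth map $\Psi$ of a compact connected surface which is a branched minimal immersion in the interior and has $\partial_\nu\Psi\perp TN$ on the boundary.

A *variation* of $\Phi$ is a field $w(z)=Y(z,\Phi(z))$, where $Y(z,\cdot)$ is a smooth family of vector fields on $M$, tangent to $N$ when $z\in\partial\Sigma$. Fix $1<p<\infty$. For an immersion $\Phi$ put, using the induced metric,
$$\|w\|_\Phi=\|w\|_\infty+\|\nabla w\|_\infty,$$
$$E_\sigma=\mathrm{Vol}+R_\sigma,\qquad R_\sigma(\Phi)=\sigma\,\mathrm{Vol}(\Phi|_{\partial\Sigma})+\sigma^p\int_\Sigma|\mathrm{II}^\Phi|^p .$$

### Known results

The viscosity method is due to Rivière [R1]. The best known compactness theorem with free boundary is Pigati's [P, Theorem 1.1]. It takes $d=2$, $p=4$, $\Sigma$ oriented, bounded area, $\sigma_k\to0$, and
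$$|dE_{\sigma_k}(\Phi_k)[w]|\le\sigma_k^5\big(\|w\|_{\Phi_k}+\|\nabla^2w\|_{L^4}\big),\qquad \log(1/\sigma_k)\,R_{\sigma_k}(\Phi_k)\to0. \tag{1}$$
The limit is a parametrized f.b. stationary varifold. Each component of its domain has genus at most, and Euler characteristic at least, that of $\Sigma$. Such limits are regular [R2, PR1, P] and have multiplicity one ([PR2], [P, Remark 7.1]). For closed domains with $2<d<p$, the limit is known to be rectifiable [P, Remark 1.7].

The logarithmic "entropy condition" in (1) is assumed in [R1, PR2, P], and also in the recent extension by Gaia and Li to constant mean curvature [GL]. Other compactness results need a Willmore bound [GWZ], or concern special sequences produced by harmonic replacement [Su] or by almost minimization [ZZ].

### New results

For a surface, $b_1$ denotes the first Betti number mod 2, and $g$ denotes half the rank of the mod 2 intersection form. For orientable surfaces $g$ is the genus.

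**Theorem 1.** *Let $\Phi_k:\Sigma\to M$ be immersions of bounded volume and let $\varepsilon_k\to0$. Assume one of the following.*

**(V)** *The $\Phi_k$ are smooth, $\sigma_k\to0$, $R_{\sigma_k}(\Phi_k)\to0$, and for all variations*
$$|dE_{\sigma_k}(\Phi_k)[w]|\le\varepsilon_k\big(\|w\|_{\Phi_k}+\sigma_k\|\nabla^2w\|_{L^p}\big).$$

**(PS)** *The $\Phi_k$ are $C^1$, and $|d\mathrm{Vol}(\Phi_k)[w]|\le\varepsilon_k\|w\|_{\Phi_k}$ for all variations.*

*Then a subsequence of $V(\Phi_k)$ converges to a varifold $V$ with the following properties.*

**(a)** *$V$ is integral and f.b. stationary. Here $\Sigma$ may depend on $k$.*

**(b)** *If $d=2$, then $V=\sum_iV(\Psi^i)$ for finitely many f.b. minimal surfaces $\Psi^i:\Sigma^i\to M$, each counted once, with*
$$\sum_i b_1(\Sigma^i)\le b_1(\Sigma),\qquad \sum_i g(\Sigma^i)\le g(\Sigma).$$
*If $\Sigma$ is orientable, so are the $\Sigma^i$. If $\Sigma$ is connected, then $\chi(\Sigma^i)\ge\chi(\Sigma)$.*

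In conformal charts the convergence is strong in $W^{1,2}_{\rm loc}$ away from finitely many points (Proposition 12).

Condition (1) implies (V) with $\varepsilon_k=\sigma_k^4$, so Theorem 1 contains Pigati's theorem. To my knowledge, the following points are new, even for closed domains.

- The logarithm is removed, $\sigma_k^5$ is relaxed to $o(\sigma_k)$, and every $p>1$ is allowed.
- Under (PS) there is no curvature hypothesis at all.
- The domain may be non-orientable.
- For $d\ge3$ the limit is integral.

The hypothesis on $R_\sigma$ is optimal in the following sense.

**Proposition 2.** *For every $\delta>0$ there are immersed tori in a flat 3-torus, exactly critical for $E_{\sigma_k}$ with $\sigma_k\to0$, which have bounded area and $R_{\sigma_k}=\delta$, and whose varifold limit is not rectifiable.*

Theorem 1 also extends [P, Corollary 1.6], with a proof that uses neither a penalization nor Struwe's monotonicity trick.

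**Corollary 3.** *Let $\mathcal F$ be a nonempty family of nonempty compact sets of smooth immersions, invariant under isotopies of the space of smooth immersions. Then $\inf_{A\in\mathcal F}\max_A\mathrm{Vol}$ is the mass of a varifold as in Theorem 1.*

### Method and credit

In [R1, P] the logarithm comes from integrating the error in the monotonicity formula from scale $\sigma$ to scale $1$. We replace that step by a non-concentration estimate for matrix fields with bounded divergence (Lemma 6).

Estimates of this kind, and their proof by heat flow, are due to Gennaioli and Rindler [GR]. They have been used for anisotropic Michael–Simon inequalities [FT, DGPR], following the projection method of Almgren and De Philippis–Pigati [DP]. I claim no novelty for Lemma 6, but include a short proof. Lemma 7(ii) is Allard's strong constancy lemma [A2], proved as in [DDG]. Localizing ambient variations in the domain and mollifying them at scale $\sigma$ come from [R1, P], as does the scheme of Lemma 10.

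The main new argument is the proof of multiplicity one in Section 5. Like [PR2], it descends through scales. However, [PR2] ends at a scale where curvature is controlled, and we have no such scale. We instead track the sign of a projected Jacobian and apply Stoïlow's theorem.

### Results used

Balls $B_r(y)$ are Euclidean. Besides textbook facts, we use the following.

**(F1)** [A1, 5.5] A varifold with locally bounded first variation and a.e. positive upper density is rectifiable.

**(F2)** [A1, 7.1] A compactly supported 2-varifold $W$ with bounded first variation satisfies
$$\|W\|\{\Theta^2\ge1\}\le C\,\|W\|(\mathbb R^Q)^{1/2}\,\|\delta W\|(\mathbb R^Q).$$

**(F3)** [Si, 41.1] A $d$-varifold which is stationary in a ball and supported in a $d$-plane is a constant multiple of that plane in the ball.

**(F4)** [P, Remark 4.4] A f.b. stationary 2-varifold satisfies $\|V\|(B_r(y))\le C(M,N)\|V\|(M)\,r^2$.

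**(F5)** [P, Theorem 1.4] Let $\Psi$ be a nonconstant weakly conformal $W^{1,2}$ map from a compact connected Riemann surface to $M$, with boundary values in $N$. Suppose that for every smooth $f\ge0$ and a.e. $t>0$, with $\omega=\{f>t\}$, the varifold $V(\Psi,\omega)$ is f.b. stationary outside $\Psi(\partial\omega)$, and is stationary in $M\setminus\Psi(\partial\omega)$ when $f$ is supported in the interior. Then $\Psi$ is a f.b. minimal surface.

**(F6)** [St], [AIM, §5.5] A continuous open map $\mathbb C\to\mathbb C$ with totally disconnected fibres is a local homeomorphism outside a closed discrete set. A nonconstant $K$-quasiregular map of $\mathbb C$ equals $H\circ\varphi$, where $H$ is entire and $\varphi$ is a $K$-quasiconformal homeomorphism of $\mathbb C$ fixing $0$ and $1$.

## 2. Almost stationary sequences

For $U\subset\Sigma$ open, write $\partial U=\overline U\setminus U$. Let $\Phi$ be Lipschitz and let $X$ be a smooth vector field on $M$. Call $(U,X)$ *admissible* if $X$ vanishes near $\Phi(\partial U)$ and, in case $U$ meets $\partial\Sigma$, $X$ is tangent to $N$.

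A sequence of Lipschitz maps $\Phi_k$ of bounded volume is *almost stationary* if there are measures $\lambda_k\ge0$ on $\Sigma$ with $\lambda_k(\Sigma)\to0$ and
$$|\delta V(\Phi_k,U)(X)|\le\lambda_k(U)\,\|X\|_{C^1}\quad\text{for all admissible }(U,X). \tag{2}$$
We write $\alpha_k$ for the volume measure that $\Phi_k$ induces on $\Sigma$.

**Lemma 4.** *Each of (V) and (PS) implies that $(\Phi_k)$ is almost stationary.*

*Proof.* We drop the index $k$. If $(U,X)$ is admissible, then $w_X=1_U\,X\circ\Phi$ is a variation supported in $U$, and $\|w_X\|_\Phi\le C\|X\|_{C^1}$.

Under (PS), the Hahn–Banach and Riesz theorems give
$$d\mathrm{Vol}[w]=\int w\cdot da+\int\nabla w\cdot db,$$
where the measures $a,b$ have mass at most $\varepsilon$. Take $\lambda=C(|a|+|b|)$.

Under (V), we represent $dE_\sigma[w]$ in the same way, with an extra term $\int\sigma\nabla^2w\cdot f\,d\alpha$, where $\|f\|_{L^{p'}}\le\varepsilon$. Let $(U,X)$ be admissible with $\|X\|_{C^1}=1$. There is an admissible $(U,X')$ with
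$$\|X-X'\|_\infty\le C\sigma,\qquad \|X'\|_{C^1}+\sigma\|X'\|_{C^2}\le C.$$
To construct it, mollify $X$ at scale $\sigma$. The result is $O(\sigma)$ within distance $2\sigma$ of $\Phi(\partial U)$, so cutting it off there at scale $\sigma$ preserves these bounds. If $X$ is tangent to $N$, cut off the normal component near $N$ in the same way.

Put $v=\sigma|\mathrm{II}|$ and let $\alpha^\partial$ be the induced measure on $\partial\Sigma$. The divergence theorem gives
$$|d\mathrm{Vol}[w_X-w_{X'}]|\le C\int_Uv\,d\alpha+C\sigma\alpha^\partial(U).$$
Pulling back the metric of $M$ by the flow of $X'$ changes the metric at rate $O(1)$ and its connection at rate $O(1/\sigma)$. So $v$ changes at rate $O(1+v)$, and
$$|dR_\sigma[w_{X'}]|\le C\int_U(v^p+v^{p-1})\,d\alpha+C\sigma\alpha^\partial(U).$$
The chain rule gives $\sigma|\nabla^2w_{X'}|\le C(1+v)$. Hence (2) holds with
$$\lambda=C\Big(|a|+|b|+\sigma\alpha^\partial+\big(v+v^{p-1}+v^p+|f|(1+v)\big)\alpha\Big).$$
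The mass of $\lambda$ tends to zero by Hölder's inequality. The constants do not depend on $\Sigma$. ∎

## 3. Integrality

Theorem 1(a) follows from Lemma 4 and the next result.

**Theorem 5.** *Let $O\subset M$ be open, let $V_k$ be integral $d$-varifolds in $M$, and suppose $c_kV_k\to V$ with $c_k>0$. Assume that*
$$c_k|\delta V_k(X)|\le\varepsilon_k\|X\|_{C^1},\qquad\varepsilon_k\to0,$$
*for all fields $X$ tangent to $N$ and supported in $O$. If $c_k=1$, then $V$ is f.b. stationary and integral in $O$. If $c_k\to\infty$, then $V=0$ in $O$.*

For a $d\times d$ matrix $A$ put $\ell(A)=\min_{|e|=1}Ae\cdot e$. This function is concave, positively 1-homogeneous and 1-Lipschitz, and $|A\xi|\ge\ell(A)|\xi|$. Divergences are taken row by row.

**Lemma 6.** *Let $T_k\in C_c^\infty(\mathbb R^d,\mathbb R^{d\times d})$. If $\|T_k\|_1+\|\operatorname{div}T_k\|_1$ is bounded and $\int\min(|T_k|,1)\to0$, then $\limsup\int\ell(T_k)\le0$.*

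*Proof.* We may assume that the bound is $1$. Fix $\epsilon,\tau\in(0,1)$ and $K\ge1$. Choose a nonzero $a_k\in C_c^\infty$ with $a_k\ge\sqrt\tau\,|\operatorname{div}T_k|$ and $\|a_k\|_1\le2\sqrt\tau$.

Let $W=(T,a)$ solve the heat equation with initial value $(T_k,a_k)$. Put $u=|W|$, $h=\operatorname{div}T$ and $\Box=\partial_t-\Delta$. For $t>0$ we have
$$u>0,\qquad \sqrt\tau\,|h|\le u,\qquad \|u\|_1\le3,\qquad \|h\|_1\le1 .$$
With $G=u|\nabla(W/u)|^2$, direct computation gives $\Box u=-G$ and $|\nabla W|^2=|\nabla u|^2+uG$.

Put $c=\ell(T)-\epsilon u$. Since $\ell(T)$ is a minimum of solutions of the heat equation, $\Box c\ge\epsilon G$ weakly. Also $|\nabla c|\le2|\nabla W|$.

On the open set $\mathcal O=\{c>-\epsilon u/2\}$ we have $\ell(T/u)>\epsilon/2$ and $|c|\le u$. The identity $h=(T/u)\nabla u+u\operatorname{div}(T/u)$ then gives $\frac\epsilon2|\nabla u|\le|h|+\sqrt{d\,uG}$. So there is $C_\epsilon\ge1$ with
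$$|\nabla W|^2/u\le C_\epsilon\,(G+|h|^2/u)\quad\text{on }\mathcal O.$$

Let $\eta=\epsilon/(6C_\epsilon)$ and $\zeta(s)=(s/(s+K))^\eta$. Both $|s\zeta'|$ and $|s^2\zeta''|$ are at most $\eta\zeta$. Therefore, on $\mathcal O$,
$$\begin{aligned}\Box(\zeta(u)c)&=\zeta\,\Box c-c\,(\zeta'G+\zeta''|\nabla u|^2)-2\zeta'\nabla u\cdot\nabla c\\&\ge\zeta\,\big(\epsilon G-6\eta|\nabla W|^2/u\big)\ \ge\ -\tau^{-1/2}|h| .\end{aligned}$$

Let $F=\min(c,\zeta(u)c)$. On $\mathcal O$ it is a minimum of two supersolutions of $\Box F=-\tau^{-1/2}|h|$. On the open set $\{c<0\}$ it equals $c$. Hence $\Box F\ge-\tau^{-1/2}|h|$ everywhere. Since $|F|\le2u$ has Gaussian decay, integration gives
$$\int F(0)\le\int F(\tau)+\sqrt\tau .$$

At time $\tau$ we have $F\le\zeta(u)u\le(3\tau^{-d/2}/K)^\eta u$. At time $0$ we have $F\ge c-(1-\zeta(u))u\ge c-\min(u,K)$. Thus
$$\int\ell(T_k)\le3\epsilon+3\sqrt\tau+3\big(3\tau^{-d/2}/K\big)^\eta+K\int\min(|T_k|,1).$$
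Let $k\to\infty$, then $K\to\infty$, and then $\tau,\epsilon\to0$. ∎

We identify a $d$-plane $S$ with the orthogonal projection onto it. For a fixed $d$-dimensional subspace $P$, let $\pi_P:\mathbb R^Q\to P$ be the projection and put $S_P=\pi_PS\pi_P^*$. Then $\ell(S_P)\ge0$, and $S_P=I$ when $S=P$.

**Lemma 7.** *Let $V_k$ be integral $d$-varifolds with $c_kV_k\to V$ in a ball $B\subset\mathbb R^Q$ centred at $0$. Suppose that $c_k|\delta V_k(X)|\le o(1)\|X\|_{C^1}$ for $X\in C_c^\infty(B,P)$. Let $\phi\in C_c^\infty(B,[0,1])$.*

*(i) If $c_k\to\infty$, then $\int\phi\,\ell(S_P)\,dV=0$.*

*(ii) If $c_k=1$ and $V$ is the plane $P$ with constant multiplicity $\theta$, then $\theta\in\mathbb Z$, and $(\pi_P)_\#(\phi\|V_k\|)\to\theta\phi\,\mathcal L^d$ in total variation.*

*Proof.* Let $A_k=(\pi_P)_\#(c_k\phi\,S_PV_k)$, a matrix-valued measure on $P$. Testing with $X=\phi\,Y\circ\pi_P$ gives
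$$\Big|\int DY:dA_k\Big|\le C\sup|Y|+o(1)\sup|DY|,$$
with suprema over $\pi_P(\operatorname{spt}\phi)$. By Hahn–Banach there are measures $E_k,h_k$ on this compact set such that $\operatorname{div}(A_k-E_k)=h_k$, the mass of $E_k$ tends to zero, and the mass of $h_k$ is bounded.

(i) Since $V_k$ is integral, $A_k$ is concentrated on a set $Z_k$ with
$$\mathcal L^d(Z_k)\le\|V_k\|(\operatorname{spt}\phi)=O(1/c_k).$$
As the mollification radius tends to zero, the mollifications of $A_k$ tend to zero a.e. outside $Z_k$. So sufficiently fine mollifications $T_k$ of $A_k-E_k$ satisfy the hypotheses of Lemma 6. Concavity and homogeneity of $\ell$ give
$$\int\ell(T_k)\ge c_k\int\phi\,\ell(S_P)\,dV_k-o(1),$$
and (i) follows.

(ii) Let $\Theta_k$ be the multiplicity of $V_k$ and put $u_k(y)=\sum_{\pi_Px=y}\phi(x)\Theta_k(x)$. The planes of $V_k$ tend to $P$ in measure. By the area formula, both $A_k-u_kI\mathcal L^d$ and $(\pi_P)_\#(\phi\|V_k\|)-u_k\mathcal L^d$ tend to zero in total variation. So $\nabla u_k=\operatorname{div}E_k'+h_k$, where the mass of $E_k'$ tends to zero.

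After a mollification which changes $u_k$ by $o(1)$ in $L^1$, the Newtonian potential gives
$$u_k=\Delta^{-1}\operatorname{div}\operatorname{div}E_k'+\Delta^{-1}\operatorname{div}h_k .$$
The first term tends to zero in distributions, and also in measure by the weak $(1,1)$ Calderón–Zygmund estimate. The second term is precompact in $L^1_{\rm loc}$. Since $u_k\rightharpoonup\theta\phi$, we get $u_k\to\theta\phi$ in measure. As $u_k\ge0$ and the integrals converge, the convergence holds in $L^1$.

Finally take $\phi=1$ on $B_{2r}(0)$. On $P\cap B_r(0)$, the points $x\notin B_{2r}(0)$ contribute $o(1)$ to $u_k$ in $L^1$. The remaining contribution is integer valued, so $\theta\in\mathbb Z$. ∎

The next lemma adapts the usual boundary argument with the distance function.

**Lemma 8.** *Let $W$ be a $d$-varifold in $M$ with $|\delta W(X)|\le A\|X\|_\infty$ for all fields tangent to $N$. Then $S\subset T_xN$ for $W$-a.e. $(x,S)$ with $x\in N$. Moreover, as a varifold in $\mathbb R^Q$,*
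$$\|\delta W\|(\mathbb R^Q)\le C\big(A+\|W\|(M)\big).$$

*Proof.* Let $\rho$ be the distance from $N$ in $M$. Near $N$, let $\mathsf Q$ be the projection onto the normal space of $N$ in $M$, parallel transported along normal geodesics. Then $\mathsf Q\nabla\rho=\nabla\rho$ and $\nabla^2(\rho^2/2)=\mathsf Q+O(\rho)$. So $f_s=\sqrt{s^2+\rho^2}$ satisfies
$$\operatorname{div}_S\nabla f_s\ge s^2f_s^{-3}|\mathsf QS|^2-C .$$
The field $\nabla f_s$ vanishes on $N$ and has norm at most $1$. Testing with it, times a fixed cutoff, gives
$$\frac1s\int_{\{\rho\le s\}}|\mathsf QS|^2\,dW\le C\big(A+\|W\|(M)\big). \tag{3}$$
Letting $s\to0$ proves the first claim.

Let $X$ be tangent to $M$. Put $X_s=\zeta(\rho/s)\mathsf QX$, where the cutoff $\zeta$ equals $1$ near $0$ and vanishes on $[1,\infty)$. Then $X-X_s$ is tangent to $N$, and
$$|\operatorname{div}_SX_s|\le C\,1_{\{\rho\le s\}}\big(s^{-1}|\mathsf QS|^2|X|+|X|+|\mathsf QS||\nabla X|\big).$$
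By (3), the integral of the last term tends to zero as $s\to0$, and we obtain $|\delta W(X)|\le C(A+\|W\|(M))\|X\|_\infty$. For $X$ normal to $M$ we simply have $|\operatorname{div}_SX|\le C|X|$. ∎

*Proof of Theorem 5.* Let $c_k=1$ and $\mu=\|V\|$. Clearly $V$ is f.b. stationary in $O$. Apply Lemma 8 to $\phi V$, for cutoffs $\phi$ supported in $O$. It shows that, in $O$, $V$ has locally bounded first variation and its planes over $N$ are tangent to $N$.

For $y\in O$ let $L=T_yN$ if $y\in N$, and $L=T_yM$ otherwise. For $x$ near $y$ choose linear maps $\Pi(x):L\to T_xM$, smooth in $x$, such that $\Pi(y)$ is the inclusion and $\Pi(x)L\subset T_xN$ for $x\in N$. Let $V_k^{y,r}$ be the image of $V_k$ under $x\mapsto(x-y)/r$. For $X\in C_c^\infty(B_1,L)$ and small $r$, testing with $r\,\Pi(x)X((x-y)/r)$ gives
$$|\delta V_k^{y,r}(X)|\le Cr^{-d}\big(\varepsilon_k+r\|V_k\|(B_r(y))\big)\|X\|_{C^1}. \tag{4}$$

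At $\mu$-a.e. $y$ we have $\liminf_{r\to0} r^{-Q}\mu(\overline B_r(y))>0$. Hence there are $r_j\to0$ with
$$\mu(\overline B_{r_j}(y))\le2^{Q+1}\mu(\overline B_{r_j/2}(y)).$$
Also, $\mu$-a.e. $y\in N$ is a $\mu$-density point of $N$. Fix a point $y$ with these properties and suppose that the $d$-density of $\mu$ at $y$ is zero.

Then $c_j'=r_j^d/\mu(\overline B_{r_j}(y))\to\infty$. A subsequence of $c_j'V^{y,r_j}$ converges in $B_1$ to a nonzero varifold $V'$ whose planes lie in $L$. If $k_j\to\infty$ fast enough, then also $c_j'V_{k_j}^{y,r_j}\to V'$. By (4), Lemma 7(i) applies to this sequence for every $P\subset L$. Choosing $(x,P)\in\operatorname{spt}V'$ and $\phi(x)=1$ gives a contradiction.

So the upper density is positive a.e., and $V$ is rectifiable in $O$ by (F1). At $\mu$-a.e. $y$, the varifolds $V^{y,r}$ converge to a plane $P\subset L$ with multiplicity $\theta(y)$. Lemma 7(ii), applied to a diagonal sequence, gives $\theta(y)\in\mathbb Z$.

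Now let $c_k\to\infty$. By the first part, $tV=\lim\lfloor tc_k\rfloor V_k$ is integral in $O$ for every $t>0$. Hence $V=0$ in $O$. ∎

## 4. Three lemmas on surfaces

In Sections 4–6, $d=2$, the sequence $(\Phi_k)$ is almost stationary, and $V(\Phi_k)\to V$. By (F4) there is $\Lambda$ such that
$$\|V\|(B_r(y))\le\Lambda r^2\quad\text{for all }y,r. \tag{5}$$

**Lemma 9.** *There are $\epsilon_0=\epsilon_0(M,N)>0$ and $C_0=C_0(M,N,\Lambda)$ with the following property. Let $W\le V$ have mass at most $\epsilon_0$, and be integral and f.b. stationary outside $\overline B_s(y_1)\cup\overline B_s(y_2)$. Then $W$ has mass at most $C_0s^2$ and is supported in $B_{C_0s}(y_1)\cup B_{C_0s}(y_2)$.*

By Theorem 5, this applies to every limit of $V(\Phi_k,U_k)$ when $\alpha_k(U_k)\le\epsilon_0$ and $\Phi_k(\partial U_k)\subset B_s(y_1)\cup B_s(y_2)$.

*Proof.* Let $\mu=\|W\|$ and $a=\mu(M)$. If $0\le\phi\le1$ vanishes near the two balls, Lemma 8 and (F2), applied to $\phi W$, give
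$$\mu\{\phi=1\}\le C\Big(\int\phi\,d\mu\Big)^{1/2}\int(\phi+|\nabla\phi|)\,d\mu .$$
Take $\phi=1$ outside the doubled balls. Then $a-8\Lambda s^2\le C\sqrt a\,(a+\Lambda s)$. For $\epsilon_0$ small this gives $a\le C_0s^2$.

Let $y\in\operatorname{spt}\mu$ lie at distance $R>0$ from the balls, and put $m(t)=\mu(B_t(y))$. Radial cutoffs give $m\le C\sqrt m\,(m+m')$ for a.e. $t<R$. Thus $(\sqrt m)'\ge c>0$, and $c^2R^2\le a\le C_0s^2$. Enlarging $C_0$ finishes the proof. ∎

We will use the following standard *slicing* fact. Let Lipschitz maps $\Psi_k$ converge weakly in $W^{1,2}_{\rm loc}$, and let $f$ be smooth. Then on almost every compact level set of $f$, some subsequence converges uniformly. This follows from the coarea formula, Fatou's lemma and the one-dimensional Sobolev embedding.

Let $\Omega$ be open in $\mathbb C$ or in the closed upper half-plane. A *disc* $D_r\Subset\Omega$ means an interior disc or a half-disc centred on the boundary line. Its boundary is taken relative to $\Omega$.

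**Lemma 10.** *Let $\Psi_k\rightharpoonup\Psi$ in $W^{1,2}_{\rm loc}(\Omega,\mathbb R^Q)$, with $\Psi_k$ locally Lipschitz, and let $\nu_k=\frac12|\nabla\Psi_k|^2\mathcal L^2\rightharpoonup\nu$. Suppose that for some $C_1\ge1$ the following holds.*

**(H)** *If $D$ is a disc and $\Psi_k(\partial D)\subset B_s(y)$ along a subsequence, then $\nu(D)\le C_1s^2$, and $\nu_k\big(D\setminus\Psi_k^{-1}(B_{C_1s}(y))\big)\to0$ along that subsequence.*

*Then $\Psi$ is continuous and $\nu\ll\mathcal L^2$. Moreover, for all discs $D_{2r}$ and compact $K\subset\Omega$,*
$$(\operatorname{osc}_{D_r}\Psi)^2+\nu(D_r)\le C\int_{D_{2r}}|\nabla\Psi|^2, \tag{6}$$
$$\int_K\min(1,|\Psi_k-\Psi|)\,d\nu_k\to0. \tag{7}$$

*Proof.* By slicing and the Courant–Lebesgue lemma, there is $t\in(r,2r)$ such that (H) applies to $D_t$ whenever $s^2>C\int_{D_{2r}}|\nabla\Psi|^2$. Along the corresponding subsequence, the functions $(|\Psi_k-y|-C_1s)_+$ vanish on $\partial D_t$ and their energy on $D_t$ tends to zero. So $|\Psi-y|\le C_1s$ a.e. on $D_t$. This proves (6) and continuity.

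Cover a compact null subset of the interior, or a compact boundary segment, by small discs whose doubles have bounded overlap. Then (6) shows that the set is $\nu$-null. So $\nu\ll\mathcal L^2$.

Given $\delta>0$ and any subsequence, cover $K$ by finitely many discs as above with $s\le\delta$, extracting further subsequences finitely many times. Then $|\Psi_k-\Psi|\le2C_1\delta$ on $K$, outside a set of $\nu_k$-measure $o(1)$. This proves (7). ∎

**Lemma 11.** *Let $\Psi$ be a nonconstant continuous $W^{1,2}_{\rm loc}$ map on a connected surface, with $\int_{\Psi^{-1}(B_r(y))}|\nabla\Psi|^2\le Cr^2$ for all $y,r$. Then its fibres are totally disconnected.*

*Proof.* Otherwise some fibre $\Psi^{-1}(y)$ contains a nondegenerate continuum $K$. Choose a closed disc $D$ disjoint from this fibre. Compose $\Psi$ with the logarithmic cutoff which equals $1$ on $B_{r^2}(y)$ and $0$ outside $B_r(y)$. For small $r$ the resulting function equals $1$ near $K$, vanishes on $D$, and has energy $O(1/\log r^{-1})$. This is impossible, since a nondegenerate continuum has positive capacity. ∎

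## 5. Multiplicity one

Let $U$ be disjoint from $\partial\Sigma$, and let $Y\in C^\infty(\mathbb R^Q,\mathbb R^Q)$ vanish near $\Phi_k(\partial U)$. Splitting $Y$ into its parts tangent and normal to $M$, we get from (2)
$$|\delta V(\Phi_k,U)(Y)|\le C\lambda_k(U)\sup_M(|Y|+|DY|)+C\int_U|Y\circ\Phi_k|\,d\alpha_k. \tag{8}$$
Consider a rescaled map $\Psi=(\Phi_k-y)/\kappa$ with $\kappa\le1$. If $Y$ vanishes near $\Psi(\partial U)$, then (8) gives
$$|\delta V(\Psi,U)(Y)|\le C\kappa^{-2}\big(\lambda_k(U)+\kappa\,\alpha_k(U)\big)\|Y\|_{C^1}. \tag{9}$$

**Proposition 12.** *Identify open subsets of $\Sigma$, by charts depending on $k$, with the unit disc or half-disc $\Omega$. Let $\nu_k=\frac12|\nabla\Phi_k|^2\mathcal L^2$. Assume that*
$$\nu_k(\Omega)\le\epsilon_0,\qquad(\nu_k-\alpha_k)(\Omega)\to0,\qquad\Phi_k\rightharpoonup\Psi\text{ in }W^{1,2}(\Omega).$$
*Then $\Psi$ is continuous and $\Phi_k\to\Psi$ strongly in $W^{1,2}_{\rm loc}(\Omega)$.*

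*Proof.* Recall that $\nu_k\ge\alpha_k$. We may assume $\nu_k\rightharpoonup\nu$. Lemma 9 gives (H). So $\Psi$ is continuous, $\nu=m\mathcal L^2$, and $\Psi_\#\nu\le\|V\|$ by (7).

It suffices to prove that $m\le J\Psi$ a.e., where $J$ denotes the Jacobian. Indeed, $J\Psi\le\frac12|\nabla\Psi|^2$, so then no energy is lost in the limit.

**Step 1: blow-up to a linear map.** Let $z_0$ be an interior Lebesgue point of $m$ and an $L^2$-Lebesgue point of $\nabla\Psi$, with $m_0=m(z_0)>0$. Put $A=\nabla\Psi(z_0)$.

The maps $(\Psi(z_0+r\,\cdot)-\Psi(z_0))/r$ have gradients converging to $A$ in $L^2_{\rm loc}$ as $r\to0$. By (6) they are equicontinuous, so they converge locally uniformly to $A$. Hence (5) gives
$$m_0\,\mathcal L^2\big(D_1\cap A^{-1}(B_s(0))\big)\le\Lambda s^2\quad\text{for all }s>0 .$$
This forces $A$ to have rank 2. Identify its image $P$ isometrically with $\mathbb C$ so that $\det A>0$, and put $\theta=m_0/\det A$. We must show that $\theta\le1$.

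Take $r_j\to0$ and put
$$\Psi_j=\big(\Phi_{k_j}(z_0+r_j\,\cdot)-\Psi(z_0)\big)/r_j\quad\text{on }D_2 .$$
From now on $\nu_j,\alpha_j,\lambda_j$ denote the measures of index $k_j$, pulled back to $D_2$ and divided by $r_j^2$. If $k_j\to\infty$ fast enough, then $\Psi_j\rightharpoonup A$, $\nu_j\rightharpoonup m_0\mathcal L^2$, and
$$\int_{D_2}\min(1,|\Psi_j-A|)\,d\nu_j\to0,\qquad(\lambda_j+\nu_j-\alpha_j)(D_2)\to0. \tag{10}$$

By slicing we may assume uniform convergence on some $\partial D_t$ with $1<t<2$. Let $B$ be a ball about $0$ whose closure misses $A(\partial D_t)$. By (9), (10) and (F3), the varifolds $V(\Psi_j,D_t)$ converge in $B$ to $P$ with multiplicity $\theta$, and Lemma 7(ii) applies to them.

Fix a small $\rho>0$ and a cutoff $\phi\in C_c^\infty(B)$ equal to $1$ near $A(\overline D_{2\rho})$. Put $\psi_j=\pi_P\Psi_j$. The varifold convergence and (10) give
$$\beta_j:=\nu_j-|\det\nabla\psi_j|\,\mathcal L^2\ge0,\qquad\beta_j(D_{2\rho})\to0. \tag{11}$$
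On $D_{2\rho}$ we can also split $\nu_j$ into nonnegative parts as
$$\nu_j=\nu_j'+\nu_j'',\qquad(\psi_j)_\#\nu_j'\le\theta\mathcal L^2,\qquad\nu_j''(D_{2\rho})\to0. \tag{12}$$
To see this, let $\gamma_j=(\pi_P)_\#(\phi\|V(\Psi_j,D_t)\|)$, and let $f_j\in[0,1]$ be the density of $\min(\gamma_j,\theta\mathcal L^2)$ with respect to $\gamma_j$. Lemma 7(ii) gives $\int(1-f_j)\,d\gamma_j\to0$. So we can take $\nu_j'=f_j(\psi_j)\,\phi(\Psi_j)\,\alpha_j$.

**Step 2: choice of a point and a scale.** Suppose that $\theta>1$. By (11) and weak continuity of determinants,
$$|\det\nabla\psi_j|\rightharpoonup m_0,\qquad\det\nabla\psi_j\rightharpoonup m_0/\theta$$
as measures on $D_{2\rho}$. So the $\nu_j$-measure of $D_\rho\cap\{\det\nabla\psi_j<0\}$ stays bounded below.

The measure $\omega_j=\lambda_j+\beta_j+\nu_j''$ has mass $o(1)$ on $D_{2\rho}$. By the Besicovitch maximal inequality with respect to $\nu_j$, there are $\delta_j\to0$ and Lebesgue points $z_j\in D_\rho$ of $\det\nabla\psi_j$ such that
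$$\det\nabla\psi_j(z_j)<0,\qquad\omega_j(D_r(z_j))\le\delta_j\,\nu_j(D_r(z_j))\quad\text{for all }0<r\le\rho. \tag{13}$$

Define the continuous functions
$$e_j(r)=\nu_j(D_r(z_j)),\qquad s_j(r)=\int_{D_r(z_j)}\det\nabla\psi_j .$$
They converge uniformly on $(0,\rho]$ to $m_0\pi r^2$ and $m_0\pi r^2/\theta$, respectively. For each $j$, $s_j(r)<0$ when $r$ is small, and $e_j>0$.

Let $\Gamma>4$ be a constant depending only on $\theta$, to be fixed in Step 5. Let $t_j$ be the largest $r\in(0,\rho]$ at which $s_j(r)\le0$ or $e_j(r)\ge\Gamma e_j(r/2)$. Then $t_j\to0$ and $e_j(r)\le\Gamma e_j(r/2)$ on $[t_j,\rho]$. By continuity,
$$s_j(t_j)=0\quad\text{or}\quad e_j(t_j)=\Gamma e_j(t_j/2). \tag{14}$$

**Step 3: a second blow-up.** Put
$$\tilde\Psi_j=\big(\Psi_j(z_j+t_j\,\cdot)-a_j\big)/\sqrt{e_j(t_j)},$$
where $a_j$ makes the mean on $D_1$ zero. A tilde on a measure means that it is pulled back and divided by $e_j(t_j)$. Relative to $\Phi_{k_j}$, the target is rescaled by $\kappa_j=r_j\sqrt{e_j(t_j)}\to0$.

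We have $\tilde\nu_j(D_1)=1$, and $\tilde\nu_j(D_{2^i})\le\Gamma^i$ for each $i\ge0$ and large $j$. By (13), $\tilde\omega_j\to0$ on bounded sets. Along a subsequence, $\tilde\Psi_j\rightharpoonup\psi$ in $W^{1,2}_{\rm loc}(\mathbb C)$ and $\tilde\nu_j\rightharpoonup\tilde\nu$. The energy of the component of $\tilde\Psi_j$ normal to $P$ is bounded by $\tilde\beta_j$. So $\psi$ takes values in $P=\mathbb C$.

We check (H) for this sequence. Let $\tilde\Psi_j(\partial D)\subset B_s(y)$. The disc $D$ corresponds to open sets $U_j\subset\Sigma$ with
$$\alpha_{k_j}(U_j)=O(\kappa_j^2),\qquad\lambda_{k_j}(U_j)=o(\kappa_j^2),\qquad\Phi_{k_j}(\partial U_j)\subset B_{s\kappa_j}(y_j).$$
We may assume $y_j\to y_\infty$. Let $\mu_j=\kappa_j^{-2}\|V(\Phi_{k_j},U_j)\|$. Theorem 5, with $c_j=\kappa_j^{-2}$, shows that $\mu_j\to0$ away from $y_\infty$. Hence $\int|x-y_j|\,d\mu_j\to0$.

Now use (8) with
$$Y(x)=\zeta\big(|x-y_j|/(s\kappa_j)\big)\,(x-y_j),$$
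where $\zeta$ is nondecreasing, $\zeta=0$ on $[0,1]$ and $\zeta=1$ on $[2,\infty)$. These fields are bounded in $C^1$ on $M$, and $\operatorname{div}_SY\ge2\zeta$. Thus $\mu_j(\mathbb R^Q\setminus B_{2s\kappa_j}(y_j))\to0$. Together with (12), which is scale invariant, this also gives $\tilde\nu(D)\le4\pi\theta s^2$. So (H) holds.

By Lemma 10 and (12), $\psi$ is continuous, $\tilde\nu=\tilde m\mathcal L^2$, $\tilde\nu(D_1)=1$, and
$$\psi_\#\tilde\nu\le\theta\mathcal L^2. \tag{15}$$
If $E$ is a compact set on which $\psi$ is Lipschitz, then
$$\tilde\nu(E)\le\theta\mathcal L^2(\psi(E))\le\theta\int_E|\det\nabla\psi|.$$
Countably many such sets cover almost all of $\mathbb C$. Together with lower semicontinuity of the energy, this gives
$$|\det\nabla\psi|\le\tfrac12|\nabla\psi|^2\le\tilde m\le\theta\,|\det\nabla\psi|\quad\text{a.e.} \tag{16}$$
In particular $\psi$ is nonconstant. By (15) and Lemma 11, its fibres are totally disconnected.

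**Step 4: $\psi$ is open.** Let $O$ be a neighbourhood of a point $z$, and put $y=\psi(z)$. Since the fibre over $y$ is closed and totally disconnected, there is $f\in C_c^\infty(O)$ with $f(z)=1$ which takes only the values $0$ and $1$ on this fibre.

Choose a regular value $t\in(0,1)$ such that a subsequence of $\tilde\Psi_j$ converges uniformly on $\{f=t\}$. Put $U=\{f>t\}$, so that $y\notin\psi(\partial U)$. By (7) and (9), a limit of $V(\tilde\Psi_j,U)$ has weight $\psi_\#(\tilde\nu|_U)$ and is stationary near $y$. By (F3), it is a constant multiple of $P$ near $y$.

This constant is positive. Otherwise $\tilde m$ would vanish near $z$, and $\psi$ would be constant near $z$ by (16). Hence $\psi(\overline U)\subset\psi(O)$ contains a neighbourhood of $y$ in $P$.

**Step 5: the contradiction.** By (F6), $\psi$ is a local homeomorphism outside a closed discrete set. The complement of that set is connected, so $\det\nabla\psi\ge0$ a.e. or $\det\nabla\psi\le0$ a.e. By (16),
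$$\Big|\int_{D_1}\det\nabla\psi\Big|\ge1/\theta .$$
The integral is the limit of $s_j(t_j)/e_j(t_j)$, because determinants are weakly continuous and $\tilde\nu(\partial D_1)=0$. So the first alternative in (14) fails for large $j$, and therefore $\tilde\nu(D_{1/2})=1/\Gamma$.

By (16), either $\psi$ or $\bar\psi$ is $2\theta$-quasiregular. Write it as $H\circ\varphi$ as in (F6). By (15), (16) and the area formula, $H$ takes almost every value at most $\theta$ times. By Picard's theorem, $H$ is a polynomial of degree at most $\theta$.

Compactness of normalized quasiconformal maps gives $R=R(\theta)$ with $\varphi(D_1)\subset D_R$ and $D_{1/R}\subset\varphi(D_{1/2})$. All norms on polynomials of bounded degree are equivalent, so
$$1=\tilde\nu(D_1)\le\theta\int_{D_R}|H'|^2\le\Gamma_0\int_{D_{1/R}}|H'|^2\le\Gamma_0\,\tilde\nu(D_{1/2}).$$
Here $\Gamma_0$ depends only on $\theta$, and not on $\Gamma$. Choosing $\Gamma>\max(4,\Gamma_0)$ in Step 2 gives a contradiction. Hence $\theta\le1$. ∎

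## 6. Proof of Theorem 1(b)

Call $(\Phi_k,g_k)$ *good* if $(\Phi_k)$ is almost stationary and the $g_k$ are smooth metrics on $\Sigma$ for which Dirichlet energy minus area tends to zero. The sequences of Theorem 1 are good: take $g_k$ sufficiently close to the induced metric.

We prove (b) for all good sequences, splitting off one minimal surface at a time. We pass to subsequences freely. If $V=0$ there is nothing to prove. Otherwise fix a component $\Sigma_0$ of $\Sigma$ whose area stays bounded below.

**Step 1: a nonconstant limit.** If $\Sigma_0$ is closed and orientable, let $\hat\Sigma_k=(\Sigma_0,g_k)$ and let $q$ be the identity. Otherwise let $q:\hat\Sigma_k\to\Sigma_0$ be the complex double. This is a closed connected Riemann surface, and $q$ is the quotient by an antiholomorphic involution.

Give $\hat\Sigma_k$ an invariant conformal metric which either has curvature $\pm1$, or is flat with injectivity radius $1$. It descends to a metric on $\Sigma_0$ with geodesic boundary, which we may take to be $g_k$. Put $i_k=\min(1,\operatorname{inj})$. Let $\hat\nu_k$ be the energy measure of $\Phi_k\circ q$, and let $\hat B(z,r)$ denote geodesic balls.

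We claim that $\sup_z\hat\nu_k(\hat B(z,i_k(z)))$ does not tend to zero. Suppose it does. By the thick–thin decomposition, $\hat\Sigma_k$ is covered by boundedly many such balls and boundedly many conformally embedded cylinders $[0,L]\times S^1$. Each unit segment of these cylinders is itself covered by boundedly many such balls. For a flat torus, one obtains the cylinder by cutting along a shortest closed geodesic.

So some cylinder has energy bounded below, while its unit segments have energy $o(1)$ uniformly. It contains an open subcylinder $C_k$ whose energy tends to some $a\in(0,\epsilon_0)$ and whose two boundary circles have images of length $o(1)$.

The set $U_k=q(C_k)$ is open, $\partial U_k\subset q(\partial C_k)$, and $a/2-o(1)\le\alpha_k(U_k)\le a+o(1)$. This contradicts Lemma 9 with $s$ arbitrarily small, and proves the claim.

Hence, for some $\epsilon_1\in(0,\epsilon_0/2)$, there are pairs $(z,r)$ with $r\le i_k(z)$ and $\hat\nu_k(\hat B(z,r))\ge\epsilon_1$. Among them choose $(z_k,r_k)$ minimizing $r/i_k(z)$. Then
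$$\hat\nu_k\big(\hat B(z,\,r_k\,i_k(z)/i_k(z_k))\big)\le\epsilon_1\quad\text{for all }z. \tag{17}$$
On $\hat B(z_k,Rr_k)$ we have $i_k\ge c(R)\,i_k(z_k)$. Indeed, $i_k=1$ in the flat and spherical cases, and $\log\sinh\operatorname{inj}$ is 1-Lipschitz in the hyperbolic case.

Multiply the metrics by $r_k^{-2}$. The pointed surfaces $(\hat\Sigma_k,z_k)$ then converge smoothly to a complete oriented surface of constant curvature, which is flat or has finite area. Conformally, it is a closed surface minus finitely many points. The involutions, if present, either converge or move the base point to infinite distance.

In every case $(\Sigma_0,q(z_k))$ converges smoothly to $\Sigma^1\setminus F$, where $\Sigma^1$ is a compact connected conformal surface, possibly with boundary, and $F$ is finite. Use this convergence to regard $\Phi_k$ as defined on an exhaustion of $\Sigma^1\setminus F$.

By (17), Proposition 12 applies near every point. So $\Phi_k\to\Psi$ strongly in $W^{1,2}_{\rm loc}(\Sigma^1\setminus F)$. The limit is continuous there, weakly conformal, sends the boundary into $N$, and has energy at least $\epsilon_1/2$. It is bounded and has finite energy, so it belongs to $W^{1,2}(\Sigma^1)$. Also $V(\Psi)\le V$.

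**Step 2: $\Psi$ is a f.b. minimal surface.** Let $\omega\Subset\Sigma^1\setminus F$ be open and let $(\omega,X)$ be admissible for $\Psi$. Choose $f\in C_c^\infty(\omega)$ equal to $1$ near the compact set $\omega\cap\Psi^{-1}(\operatorname{spt}X)$. By slicing, for some $t\in(0,1)$ the pair $(\{f>t\},X)$ is admissible for a subsequence of the $\Phi_k$. By (2) and strong convergence,
$$\delta V(\Psi,\omega)(X)=0. \tag{18}$$

If $\Sigma^1$ is non-orientable, (18) also holds for the lift of $\Psi$ to the orientation cover. To see this, let $\omega$ be relatively compact in the punctured cover and let $y\notin\Psi(\partial\omega)$. By (5) and Lemma 11, the compact set $\omega\cap\Psi^{-1}(y)$ is totally disconnected. Cover it by finitely many disjoint open sets $\omega_i\Subset\omega$, on the closure of each of which the covering map is injective. Near $y$ we have $V(\Psi,\omega)=\sum_iV(\Psi,\omega_i)$, and (18) applies to each term. A partition of unity on $M$ proves the assertion. So for the rest of this step we may assume that $\Sigma^1$ is oriented.

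Now let $\omega\subset\Sigma^1$ be any open set with $\partial\omega\cap F=\emptyset$. By the Courant–Lebesgue lemma, there are discs shrinking to the points of $F\cap\omega$ whose boundaries have images converging to a finite set $Z$. Apply (18) to $\omega$ minus these closed discs and pass to the limit. This gives (18) for $\omega$ when $X$ also vanishes near $Z$.

By (5), cutting off $X$ at distance $s$ from $Z$ changes the first variation by $O(s)$. So (18) holds for all admissible $X$. By (F5), $\Psi^1:=\Psi$ is a f.b. minimal surface. By Lemma 9, its area exceeds $\epsilon_0$.

**Step 3: removing $\Psi^1$.** Take conformal coordinate discs or half-discs about the points of $F$. By strong convergence and the Courant–Lebesgue lemma, we can choose $\rho_k\to0$ slowly so that the following hold, with $K_k=\Sigma^1\setminus\bigcup_FD_{\rho_k}$ regarded as a subset of $\Sigma$:

- $V(\Phi_k,K_k)\to V(\Psi^1)$;
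- $\int|\partial_\vartheta\Phi_k(\rho_ke^{i\vartheta})|^2\,d\vartheta\to0$ on each circle or arc $\partial D_{\rho_k}$;
- near these curves, $g_k$ has conformal distortion at most $2$ in the coordinates.

Each of these curves has image converging to a point. Let $Z$ now denote the finite set of these points.

Let $\Sigma_k'$ be the closure of $\Sigma_k^\circ=\Sigma\setminus K_k$, with a disc attached along each circle and a half-disc attached along each arc. Extend $g_k$ over these caps with bounded conformal distortion.

Extend $\Phi_k$ over each cap as a cone, in a chart of $M$ centred at the corresponding point of $Z$. For a half-disc, use a chart in which $N$ is linear. The resulting maps $\Phi_k'$ are Lipschitz, send $\partial\Sigma_k'$ into $N$, and have energy $o(1)$ on the caps. Thus
$$V=V(\Psi^1)+\lim V(\Phi_k').$$

We check that $(\Phi_k')$ is almost stationary. Let $B_s(Z)$ be the $s$-neighbourhood of $Z$. By (5), we can choose $s_k\to0$ so slowly that the cutting curves are mapped into $B_{s_k}(Z)$, and
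$$\lambda_k(\Sigma)=o(s_k),\qquad\alpha_k(G_k)\le Cs_k^2,\quad\text{where }G_k=\Phi_k^{-1}(B_{2s_k}(Z)).$$
Let $\phi_k$ be a cutoff which vanishes on $B_{s_k}(Z)$, equals $1$ outside $B_{2s_k}(Z)$, and has $|\nabla\phi_k|\le C/s_k$.

If $(U,X)$ is admissible for $\Phi_k'$, then $(U\cap\Sigma_k^\circ,\phi_kX)$ is admissible for $\Phi_k$. Estimating $(1-\phi_k)X$ and the caps directly, we obtain (2) for $\Phi_k'$ with
$$\lambda_k'=Cs_k^{-1}\big(\lambda_k+\alpha_k|_{G_k}\big)\big|_{\Sigma_k^\circ}+C\alpha_k'|_{\rm caps}.$$
The mass of $\lambda_k'$ tends to zero.

**Step 4: topology and iteration.** The surface $\Sigma^1\sqcup\Sigma_k'$ is obtained from $\Sigma$ by cutting along $|F|$ disjoint two-sided circles and arcs, and capping both sides of each cut. These operations preserve orientability. They do not increase $g$, because the rank of the intersection form is superadditive over disjoint subsurfaces and is unchanged by capping.

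They also do not increase $b_1=b_0+b_2-\chi$. An operation along a circle raises $\chi$ by $2$, and raises each of $b_0,b_2$ by at most $1$. An operation along an arc raises $\chi$ by $1$, raises $b_0$ by at most $1$, and preserves $b_2$.

In particular the $\Sigma_k'$ have finitely many diffeomorphism types. So a subsequence of $(\Phi_k')$ is a good sequence on a fixed surface, and we can repeat the construction. Each repetition removes area at least $\epsilon_0$, so the process ends. This gives $V=\sum_iV(\Psi^i)$, the bounds on $b_1$ and $g$, and the orientability statement.

Finally let $\Sigma$ be connected. If $\Sigma$ is closed, so is each $\Sigma^i$, and $\chi(\Sigma^i)=2-b_1(\Sigma^i)\ge\chi(\Sigma)$. Otherwise $\chi(\Sigma^i)\ge1-b_1(\Sigma^i)\ge1-b_1(\Sigma)=\chi(\Sigma)$. ∎

## 7. Sharpness and min-max

*Proof of Proposition 2.* For curves, the need for some entropy condition was shown in [MR]. For surfaces, let $M=\mathbb R^3/\mathbb Z^3$ and $a=(p-1)\delta$. For $s\in\mathbb R/\mathbb Z$ put
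$$\Phi_k(s,\vartheta)=(ks,\ r_k\cos\vartheta,\ r_k\sin\vartheta),\qquad r_k=\frac a{2\pi k},\qquad\sigma_k^p=\frac{r_k^p}{p-1}.$$
By symmetry, the Euler–Lagrange operator of $E_{\sigma_k}$ at $\Phi_k$ is a constant multiple of the unit normal. The tube of radius $r$ has energy $2\pi k(r+\sigma_k^pr^{1-p})$, which is critical at $r=r_k$. So the constant is zero, and $\Phi_k$ is critical.

The area is $a$ and $R_{\sigma_k}(\Phi_k)=\delta$. The limit 2-varifold has mass $a>0$ and is supported on a circle, so it is not rectifiable. ∎

**Remark.** In part (a), where the domain may vary, the boundary term must also tend to zero. Let $N$ be a coordinate 2-torus in the same $M$. For $0<a<1/2$, remove from $N$ a square array of $k^2$ discs of radius $\sigma_k=a/k$. The remaining surface is totally geodesic, and on its boundary the conormal equals $\sigma_k$ times the curvature vector. So it is critical for $E_{\sigma_k}$. It has $R_{\sigma_k}=2\pi a^2$, and it converges to $N$ with multiplicity $1-\pi a^2$. I do not know whether the boundary term must tend to zero when the surface $\Sigma$ is fixed.

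*Proof of Corollary 3.* Let $\beta$ be the min-max value. It suffices to find a sequence satisfying (PS) whose volumes tend to $\beta$. Suppose there is none. Then there is $\epsilon>0$ such that every $C^1$ immersion with $|\mathrm{Vol}(\Phi)-\beta|\le\epsilon$ has a variation $w=Y(\cdot,\Phi)$ with
$$\|w\|_\Phi<1,\qquad d\mathrm{Vol}(\Phi)[w]<-\epsilon .$$
For fixed $Y$, these conditions are open in $C^1$.

A locally finite, locally Lipschitz partition of unity gives a vector field $\sum_i\rho_i(\Phi)Y_i(\cdot,\Phi)$ of norm at most $1$ on the manifold of $C^1$ immersions. Along its flow the volume is nonincreasing, and decreases at rate at least $\epsilon$ while it lies in $[\beta-\epsilon,\beta+\epsilon]$.

The flow is complete. Indeed, the induced metrics change by a factor at most $e^{2|t|}$, so on bounded time intervals the orbits are Lipschitz curves in $C^1$ and remain uniformly immersed.

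For each $z$, the point $y=\Phi_t(z)$ solves $\dot y=\sum_i\rho_i(\Phi_t)Y_i(z,y)$, whose right side is smooth in $(z,y)$. Hence the flow restricts to an isotopy of the space of smooth immersions.

Take $A\in\mathcal F$ with $\max_A\mathrm{Vol}\le\beta+\epsilon$. Its image at time $2$ belongs to $\mathcal F$ and has maximal volume at most $\beta-\epsilon$. This contradicts the definition of $\beta$. ∎
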